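\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spn}{span}

\title{Time-Periodic Vacuum Universes and\\ Closed Lorentzian Einstein 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spatially closed vacuum universe with zero cosmological constant cannot be periodic in time unless it is static, and a closed Lorentzian 4-manifold cannot have non-zero constant curvature. We show that the equation $\Ric=\Lambda g$, $\Lambda\neq0$, behaves differently. For $\Lambda>0$ we construct infinitely many time-periodic solutions on $\mathbb R\times S^3$. They are globally hyperbolic, geodesically complete and nowhere stationary. Passing from the group $S^3$ to the 3-dimensional anti-de Sitter group, we obtain closed Lorentzian Einstein 4-manifolds for both signs of $\Lambda$. Those with $\Lambda<0$ are geodesically incomplete, so the completeness theorem of Carri\`ere and Klingler does not extend to Einstein metrics. All these metrics come from periodic orbits of one Hamiltonian system. The proof uses no numerical computation.

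\medskip
\noindent{\it Keywords:} Einstein metric, anti-de Sitter space, left-invariant vector field, Hamiltonian system, Bianchi IX, periodic orbit, geodesic completeness.

\noindent{\it MSC:} Primary 53C50, 53C25; Secondary 83C20, 34C25.
\end{abstract}

\section{Introduction}

The sphere $|z_1|^2+|z_2|^2=1$ and the quadric $|z_1|^2-|z_2|^2=1$ in $\mathbb C^2$ are both Lie groups. The first is $S^3=\SU(2)$. The second is the anti-de Sitter group $AdS=\SU(1,1)$. Each has a frame of three left-invariant vector fields, and the two tables of commutators differ by one sign. Chang, Markina and Vasil'ev~\cite{CMV} used this analogy to carry sub-Riemannian geometry from $S^3$ to $AdS$. They defined metrics by means of the invariant frame and reduced the geometry to Hamiltonian systems of ordinary differential equations.

We apply the same idea to the Einstein equation $\Ric=\Lambda g$ in signature $(-,+,+,+)$, letting the lengths of the three fields depend on a fourth coordinate. This coordinate is timelike over $S^3$ and spacelike over $AdS$. The two groups lead to the same Hamiltonian system, with opposite signs of $\Lambda$. Its periodic orbits answer two questions.

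The first question is whether an empty, spatially closed universe can repeat itself in time without being stationary. It belongs to the circle of problems on recurrence in General Relativity studied by Avez~\cite{Avez} and Tipler~\cite{Tipler}. Under the strong energy condition, spatially closed time-periodic spacetimes are static by a theorem of Galloway~\cite{Gal}. This leaves the case $\Lambda>0$. There, Wald~\cite{Wald} showed that expanding homogeneous models of all Bianchi types other than IX approach de Sitter space. In type IX with dust, periodic orbits occur near the Einstein static universe~\cite{OOST}, but this equilibrium needs matter and is absent in vacuum. For other boundary conditions, asymptotically flat time-periodic vacuum spacetimes are stationary near infinity~\cite{AS}, and periodic solutions with $\Lambda<0$ and a helical Killing field have been found numerically~\cite{HS}.

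The second question is whether a closed (compact, without boundary) Lorentzian 4-manifold can be Einstein with $\Lambda\ne0$. Constant curvature gives no examples. Closed Lorentzian manifolds of constant curvature are complete by the theorem of Carri\`ere and Klingler~\cite{Car,Kl}. Positive curvature is then excluded in all dimensions by~\cite{CM}, and non-zero curvature is excluded in even dimensions by the Gauss--Bonnet formula~\cite{Chern}. Quotients of $AdS$ and their products with closed hyperbolic manifolds give $\Lambda<0$ in dimension 3 and in all dimensions from 5 on. There is also a Lorentzian Einstein metric on the 8-dimensional group $\SU(3)$~\cite{GLP}. These constructions miss dimension 4.

We know of no earlier answer to either question, and we answer both in the affirmative. For each $\Lambda>0$ there are infinitely many time-periodic, geodesically complete vacuum metrics on $\mathbb R\times S^3$ which have no timelike Killing field on any open set. They descend to $S^1\times S^3$ (Theorem~\ref{tS}). For each $\Lambda<0$ and each cocompact lattice $\Gamma\subset AdS$, there are infinitely many Einstein metrics on $S^1\times(\Gamma\backslash AdS)$ with incomplete lightlike geodesics (Theorem~\ref{tA}). Einstein metrics in lower dimensions have constant curvature, so 4 is the first dimension in which such incompleteness is possible.

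Several ingredients are classical. Our system is the Bianchi IX system of Misner~\cite{Mis} and of Belinskii, Khalatnikov and Lifshitz~\cite{BKL}, with a cosmological term. Its anisotropy may be viewed as a gravitational wave on $S^3$~\cite{King}, and this wave takes the place of matter. Lemma~\ref{lescape} is a version, with cosmological term, of the fact that only axisymmetric solutions escape along the channels of the Bianchi IX potential; see~\cite{Rin} for $\Lambda=0$. Producing infinitely many Einstein metrics by shooting, reflecting and counting oscillations is an idea familiar from the work of B\"ohm~\cite{Bohm}. Our incomplete geodesics are of the kind found on the group $AdS$ itself by Guediri and Lafontaine~\cite{GL}.

Section 2 introduces the frames and writes the Einstein equation for both groups at once. Section 3 studies the resulting Hamiltonian system, and Section 4 proves that it has infinitely many periodic solutions. The geometric consequences are drawn in Section 5, first for $S^3$ and then for $AdS$.

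\section{Left-invariant vector fields and Einstein metrics}

Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. Let $G$ be $S^3$ or $AdS$. We choose left-invariant vector fields $e_1,e_2,e_3$ and signs $\varepsilon_i=\pm1$ with
\begin{equation}\label{comm}
[e_j,e_k]=2\varepsilon_ie_i .
\end{equation}
On $S^3$ these are the fields of the three imaginary quaternion units, and all signs are positive. On $AdS$ we use the fields $T,X,Y$ of~\cite{CMV}, which satisfy
$$[T,X]=2Y,\qquad [X,Y]=-2T,\qquad [Y,T]=2X.$$
Any cyclic permutation of $(T,X,Y)$ may serve as $(e_1,e_2,e_3)$, and the only negative sign belongs to $T$. We shall use this freedom in Section~\ref{sAdS}.

Let $\sigma_i$ be the dual forms and put $\varepsilon=\varepsilon_1\varepsilon_2\varepsilon_3$. For positive functions $A_i(t)=a_i(t)^2$, $a_i>0$, the metric
\begin{equation}\label{metric}
g=-\varepsilon\,dt^2+\sum_{i=1}^3\varepsilon_iA_i(t)\,\sigma_i^2
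\end{equation}
on $\mathbb R\times G$ is Lorentzian in both cases. A dot denotes $d/dt$, and we write
$$h_i=\dot a_i/a_i,\qquad \theta=h_1+h_2+h_3,\qquad v=a_1a_2a_3 .$$
The $h_i$ are the principal curvatures of the slices $t=\mathrm{const}$. Multiplying $g$ by a positive constant changes $|\Lambda|$ arbitrarily, so it is enough to treat $|\Lambda|=2$.

\begin{lemma}\label{lE}
The metric~\eqref{metric} satisfies $\Ric=2\varepsilon g$ if and only if
\begin{equation}\label{ein}
\dot h_i+\theta h_i+\frac{2\big(A_i^2-(A_j-A_k)^2\big)}{v^2}=2\quad(i=1,2,3),\qquad
\dot\theta+\sum_i h_i^2=2 .
\end{equation}
\end{lemma}

\begin{proof}
Changing the signs of two of the $e_i$ preserves~\eqref{comm}. Hence every point is fixed by a Klein four-group of local isometries, and $\Ric$ is diagonal in the frame $\partial_t,e_1,e_2,e_3$.

Let $G=S^3$. The principal Ricci curvatures of a slice are $r_i=2\big(A_i^2-(A_j-A_k)^2\big)/v^2$, see~\cite{Mil}. The Gauss and Riccati equations give
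$$\Ric(e_i,e_i)=A_i(\dot h_i+\theta h_i+r_i),\qquad \Ric(\partial_t,\partial_t)=-\dot\theta-\sum_i h_i^2,$$
which proves the claim.

Let $G=AdS$. The complex fields $T,\sqrt{-1}X,\sqrt{-1}Y$ have the commutators of the frame of $S^3$. In this frame, completed by $\partial_t$, the tensor $-g$ has the same components as the metric~\eqref{metric} over $S^3$. By the Koszul formula the two Ricci tensors have the same components too. Thus~\eqref{ein} is equivalent to $\Ric(-g)=2(-g)$, and $\Ric(-g)=\Ric(g)$.
\end{proof}

Solutions of~\eqref{ein} are real analytic. For periodic solutions the slices are determined by the metric.

\begin{lemma}\label{lslice}
Consider metrics~\eqref{metric} given by non-constant periodic solutions of~\eqref{ein}. Any isometry between connected open subsets of two such spacetimes takes $dt$ to $\pm dt$. Any Killing field on an open subset is tangent to the slices.
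\end{lemma}

\begin{proof}
The three planes $\spn\{\partial_t\wedge e_i,\,e_j\wedge e_k\}$ carry different characters of the four-group, so the curvature operator preserves each of them. Each plane has signature $(+,-)$. The diagonal entries of the operator on it are the sectional curvatures of two orthogonal tangent planes. These agree for an Einstein 4-metric, and equal $K_i=\varepsilon\ddot a_i/a_i$. By self-adjointness the off-diagonal entries in an orthonormal basis are opposite. Hence both eigenvalues have real part $K_i$, and the elementary symmetric functions of $K_1,K_2,K_3$ are local invariants of $g$.

If all three were constant, then each $\ddot a_i/a_i$ would be constant. Since $\ddot a_i$ has mean zero, the constant would vanish, and the periodic function $a_i$ would be constant. So one of the invariants is a non-constant analytic function $\Phi(t)$. Isometries preserve $d\Phi=\dot\Phi\,dt$, and Killing fields annihilate it. Both assertions follow, because the zeros of $\dot\Phi$ are isolated and $dt$ has square $-\varepsilon$.
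\end{proof}

\section{Hamiltonian formalism}

Put $x_i=\log A_i$ and introduce a parameter $\tau$ by $dt=\frac12v\,d\tau$. A prime denotes $d/d\tau$. Then $x_i'=vh_i$, and the first three equations in~\eqref{ein} become
\begin{equation}\label{sys}
x_i''=(A_j-A_k)^2-A_i^2+A_1A_2A_3 .
\end{equation}
This is the Euler--Lagrange system of the Lagrangian $Q+U$, where
$$Q=x_1'x_2'+x_2'x_3'+x_3'x_1',\qquad U=\sum_iA_i^2-2\sum_iA_jA_k+2A_1A_2A_3 .$$
The Hamiltonian $H=Q-U$ is conserved. Subtracting the last equation in~\eqref{ein} from the sum of the first three turns it into $H=0$. From now on a {\it solution} means a solution of~\eqref{sys} with $H=0$. Permutations of the indices and the reversal of $\tau$ take solutions to solutions.

We first study $s=x_1+x_2+x_3$. Note that $e^s=v^2$ and $s'=v\theta$.

\begin{proposition}\label{pvol}
Every solution has the following properties.
\begin{itemize}
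\item[1.] One has $s''\geq-4e^{2s/3}$, and $s''>0$ whenever $e^s>64/27$.
\item[2.] Each of the inequalities $\theta\leq\sqrt6$ and $\theta<-\sqrt6$, once true, remains true as $\tau$ increases.
\item[3.] Let $s'(0)=0$ and $e^{s(0)}<3$. Then either the solution exists on $[0,\infty)$ with $e^s<3$, or there is a first $\tau>0$ with $e^s=3$, and $s'>0$ at that moment.
\end{itemize}
\end{proposition}

\begin{proof}
Summing~\eqref{sys}, we obtain for each $i$
$$s''=U+e^s=(A_i-A_j-A_k)^2+A_jA_k(3A_i-4).$$
Take for $A_i$ the largest coefficient. Then $A_i\geq e^{s/3}$ and $A_jA_k\leq e^{2s/3}$, which gives the first statement. The second follows from $\dot\theta=2-\sum h_i^2\leq2-\theta^2/3$.

For the third, suppose that $e^s<3$ on a bounded interval $[0,\tau_0)$. There $s''$ is bounded below, and hence so is $s'$. Also $s'=v\theta\leq\sqrt{18}$. The condition $H=0$ reads
$$\sum_i x_i'^2=s'^2-2s''+2e^s ,$$
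so all $x_i'$ are bounded and the solution extends beyond $\tau_0$. At the first moment with $e^s=3$ we have $s'\geq0$ and $s''>0$. If $s'$ vanished there, $s$ would have a strict local minimum, which is impossible.
\end{proof}

We now single out the first index. Set
$$x_1=x,\qquad x_2=y+\delta,\qquad x_3=y-\delta,\qquad A=e^x,\qquad B=e^y .$$
The system takes the form
\begin{equation}\label{xyd}
\begin{aligned}
x''&=4B^2\sinh^2\delta-A^2+AB^2,\\
y''&=A\,(A-2B\cosh\delta+B^2),\\
\delta''&=-W\delta,\qquad W=\frac{\sinh\delta}{\delta}\,\big(4B^2\cosh\delta-2AB\big),
\end{aligned}
\end{equation}
where $\sinh\delta/\delta=1$ at $\delta=0$. The condition $H=0$ becomes
\begin{equation}\label{con}
2x'y'+y'^2-\delta'^2=A^2-4AB\cosh\delta+4B^2\sinh^2\delta+2AB^2 .
\end{equation}
Besides $s=x+2y$ we use $u=y-x=3y-s$, which satisfies
\begin{equation}\label{u}
u''=-4B^2\sinh^2\delta-2A(B\cosh\delta-A).
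\end{equation}
In particular, {\it $u$ is strictly concave wherever it is positive}.

\subsection{Solutions with two equal coefficients}

The solutions with $\delta\equiv0$ are the classical Taub--NUT--de Sitter metrics. We need the even ones.

\begin{lemma}\label{ltaub}
Let $\delta\equiv0$, $x'(0)=y'(0)=0$ and $B(0)=b\in(0,2)$. Then $\rho=y'/A$ satisfies
\begin{equation}\label{taub}
\rho'=\frac P2,\quad A=\frac{P}{1+\rho^2},\quad B=b(1+\rho^2),\quad\text{where}\quad
P=2b(2-b)-4b(1-b)\rho^2+\frac23b^2\rho^4 .
\end{equation}
Moreover, $y'>0$ for $\tau>0$.
\end{lemma}

\begin{proof}
By~\eqref{xyd}, the right-hand side of~\eqref{con} equals $2y''-A^2$. Hence
$$\rho'=\frac{y''-x'y'}{A}=\frac A2(1+\rho^2)>0 .$$
So $y'>0$ for $\tau>0$, and $\rho$ may be taken as a parameter. From $dy/d\rho=2\rho/(1+\rho^2)$ we get $B=b(1+\rho^2)$. Put $P=(1+\rho^2)A$. The equation $(\rho A)'=A(A-2B+B^2)$ becomes
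$$\rho\,\frac{dP}{d\rho}-P=2B^2-4B .$$
The polynomial in~\eqref{taub} is its only smooth even solution, and $P$ is even because $x$ and $y$ are even in $\tau$.
\end{proof}

\begin{example}\label{ex}
Let $b=1/4$. Then $P=(21-18\rho^2+\rho^4)/24$ decreases from $7/8$ to $1/6$ on $0\leq\rho\leq1$, so $\rho=1$ is reached at a finite $\tau$. Up to this moment $e^s=(1+\rho^2)P/16<3$. The function $u=\log\big((1+\rho^2)^2/(4P)\big)$ goes from $\log(2/7)$ to $\log6$, with $u'>0$ for $\rho>0$. At $\rho=1$ we have
$$e^s=\frac1{48},\qquad s'=\frac{\rho P}{1+\rho^2}+\frac12\frac{dP}{d\rho}=-\frac7{12},\qquad
\theta=-\frac7{\sqrt3}<-\sqrt6 .$$
\end{example}

\subsection{Solutions with unequal coefficients}

When $\delta\equiv0$, the function $u$ can stay positive forever while the volume stays bounded. Any oscillation of $\delta$, however small, prevents this.

\begin{lemma}\label{lescape}
There is no solution with $\delta\not\equiv0$ such that $u>0$ and $e^s\leq3$ on a half-line $[\tau_0,\infty)$.
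\end{lemma}

\begin{proof}
Assume there is one, and write $L^1$ for $L^1(\tau_0,\infty)$.

{\it Step 1.} Being positive and concave, $u$ is non-decreasing, and $u''\in L^1$. Thus $A\leq cB$ with $c=e^{-u(\tau_0)}<1$. By~\eqref{u},
$$-u''\geq4B^2\sinh^2\delta+2(1-c)AB\cosh\delta .$$
Therefore
\begin{equation}\label{int}
B^2\sinh^2\delta,\quad AB\cosh\delta,\quad A^2\ \in L^1 .
\end{equation}
By~\eqref{xyd}, $s''-3e^s\in L^1$. If $e^s=AB^2$ were not integrable, $s'$ would tend to $+\infty$, contrary to $e^s\leq3$. So $x''$, $y''$ and the right-hand side of~\eqref{con} belong to $L^1$. In particular $x'\to\xi$ and $y'\to\eta$ with finite limits, and $\xi\leq\eta$ because $u'\ge0$.

{\it Step 2.} We show that $B$ is bounded away from zero. Suppose first that $\eta<0$. Then $B^2\in L^1$, and
$$|\delta''|\leq4B^2(1+\sinh^2\delta)+2AB\cosh\delta\in L^1 .$$
Hence $\delta'$ has a limit $\nu$. The left-hand side of~\eqref{con} converges and is integrable, so $\nu^2=\eta^2+2\xi\eta\geq3\eta^2$. Then $B|\sinh\delta|$ grows exponentially, contrary to~\eqref{int}. Thus $\eta\geq0$.

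Wherever $B<1$, we have $y''<AB(B-1)<0$. If $y'\leq0$ at such a point, then $B<1$ and $y''<0$ ever after, which gives $\eta<0$. So $y'>0$ wherever $B<1$, and $B\geq\min\{1,B(\tau_0)\}$.

{\it Step 3.} The inequalities $1\leq\sinh\delta/\delta\leq\cosh\delta$ give
$$|W-4B^2|\leq4B^2\sinh^2\delta+2AB\cosh\delta\in L^1 .$$
Moreover $y'^2/B\in L^1$, since $y'^2/B=y''/B-(y'/B)'$ and $y'/B$ is bounded. Make the Liouville substitution $dr=2B\,d\tau$, $\zeta=\sqrt{2B}\,\delta$. By Step 2 the variable $r$ runs over a half-line. The last equation in~\eqref{xyd} becomes
$$\frac{d^2\zeta}{dr^2}+(1+E)\zeta=0,\qquad
E=\frac{1}{4B^2}\Big(W-4B^2+\frac{y'^2}{4}-\frac{y''}{2}\Big),\qquad\int|E|\,dr<\infty .$$
Since $\delta\not\equiv0$, we may write $\zeta=R\sin\phi$, $d\zeta/dr=R\cos\phi$ with $R>0$. Then
$$\frac{d\log R}{dr}=-E\sin\phi\cos\phi,\qquad\frac{d\phi}{dr}=1+E\sin^2\phi .$$
So $R$ has a positive limit and $\phi-r$ has a finite limit. It follows that
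$$\int4B^2\delta^2\,d\tau=\int\zeta^2\,dr=\infty,$$
which contradicts~\eqref{int}.
\end{proof}

\section{Existence of periodic solutions}

The system~\eqref{xyd} is invariant under the reflections
\begin{equation}\label{refl}
(x,y,\delta)(\tau)\longmapsto(x,y,-\delta)(2\tau_0-\tau).
\end{equation}
By uniqueness, a solution with $x'=y'=\delta=0$ at $\tau_0$ is fixed by~\eqref{refl}. If these three equalities hold both at $0$ and at some $\tau_0>0$, then the Cauchy data at $2\tau_0$ and at $0$ coincide, and the solution is periodic.

We therefore consider the initial conditions
\begin{equation}\label{init}
\begin{gathered}
x'(0)=y'(0)=\delta(0)=0,\qquad\delta'(0)=w,\\
B(0)=b,\qquad A(0)=b(2-b)+\sqrt{b^2(2-b)^2-w^2}.
\end{gathered}
\end{equation}
They satisfy~\eqref{con}. The parameters range over a rectangle
$$\mathcal R=\{(b,w):\ 1/4\leq b\leq5/4,\ \ 0\leq w\leq w_0\},$$
where $w_0\in(0,7/16)$ will be chosen below. On $\mathcal R$ we have
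\begin{equation}\label{vol0}
e^{s(0)}\leq2b^3(2-b)\leq\frac{375}{128}<3,
\end{equation}
so part 3 of Proposition~\ref{pvol} applies.

To count oscillations also for $w=0$, let $\psi$ solve
$$\psi''+W\psi=0,\qquad\psi(0)=0,\quad\psi'(0)=1,$$
with $W$ evaluated along the solution. Then $\delta=w\psi$. The function $\psi$ depends continuously on $(b,w)\in\mathcal R$, and its zeros are simple.

\begin{lemma}\label{lstart}
One can choose $w_0$, an integer $N$, and for each $(b,w)\in\mathcal R$ a moment $\bar\tau>0$ in the interval of existence, such that:
\begin{itemize}
\item[1.] at each point of $[0,\bar\tau]$ one has $u<0$ or $u'>0$;
\item[2.] $e^{s(\bar\tau)}>3$ or $u(\bar\tau)>0$;
\item[3.] $\psi$ has fewer than $N$ zeros in $(0,\bar\tau]$;
\item[4.] if $b=1/4$, then $e^s<3$ on $[0,\bar\tau]$ and $\theta(\bar\tau)<-\sqrt6$;
\item[5.] if $b=5/4$, then $s'>0$ for all $\tau>0$ in the interval of existence.
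\end{itemize}
\end{lemma}

\begin{proof}
Let first $w=0$. Then $u(0)=-\log(4-2b)<0$, $u'(0)=0$, and $u''=2A(A-B)>0$ as long as $u<0$. By convexity and Proposition~\ref{pvol}, there is a first finite moment at which $u=0$ or $e^s=3$. We have $u'>0$ for all positive $\tau$ up to and including this moment. If $e^s=3$ there, then also $s'>0$. A slightly larger $\bar\tau$ has properties 1 and 2. For $b=1/4$ we take instead the moment $\rho=1$ of Example~\ref{ex}, which has properties 1, 2 and 4.

For fixed $\bar\tau$, the inequalities in 1, 2 and 4 persist under small changes of $(b,w)$. Cover the side $w=0$ by the interiors of finitely many compact neighborhoods on which they persist. For small $w_0$ these cover $\mathcal R$, and the neighborhood of $(1/4,0)$ covers the side $b=1/4$; we use it for that side. On each neighborhood $W$ is uniformly bounded on $[0,\bar\tau]$, so the Sturm comparison theorem gives property 3.

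At $(5/4,0)$ we have $e^{s(0)}=375/128>64/27$. For small $w_0$ the inequality $e^{s(0)}>64/27$ holds on the whole side $b=5/4$. Property 5 now follows from part 1 of Proposition~\ref{pvol}.
\end{proof}

Fix this $w_0$. Let $\tau^*\in(0,\infty]$ be the first moment at which
$$\text{(I)}\quad e^s=3,\qquad\text{or}\qquad\text{(II)}\quad u=0\ \text{ and }\ u'\leq0 .$$
If neither event occurs, then $\tau^*=\infty$ and the solution exists on $[0,\infty)$. Let $\tau_n$ be the $n$-th positive zero of $\psi$, with $\tau_n=\infty$ if there is none. Put $\tau_n^*=\min\{\tau^*,\tau_n\}$.

\begin{lemma}\label{lstop}
These moments have the following properties.
\begin{itemize}
\item[1.] If {\rm(I)} occurs at $\tau^*$, then $s'(\tau^*)>0$. If {\rm(II)} occurs at $\tau^*$, then $u'(\tau^*)<0$.
\item[2.] If $w>0$, then $\tau^*<\infty$. On the side $w=w_0$ the number of zeros of $\psi$ in $(0,\tau^*]$ is bounded.
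\item[3.] For every $n\geq1$ the function $\tau_n^*$ is finite and continuous on $\mathcal R$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\tau^*>\bar\tau$, then $u(\bar\tau)>0$ by property 2 of Lemma~\ref{lstart}. The next zero of $u$, if any, is an event (II). Hence
\begin{equation}\label{upos}
\tau^*>\bar\tau\quad\Longrightarrow\quad u>0\ \text{ on }\ [\bar\tau,\tau^*).
\end{equation}
By property 1 of that lemma, (II) cannot occur on $[0,\bar\tau]$. So if it occurs at $\tau^*$, then~\eqref{upos} and concavity give $u'(\tau^*)<0$. The claim about (I) is in Proposition~\ref{pvol}. This proves the first statement.

If $w>0$, then $\tau^*=\infty$ is excluded by~\eqref{upos} and Lemma~\ref{lescape}. By the first statement, the event at $\tau^*$ is a transversal crossing, so it occurs at a nearby moment for nearby parameters. Thus the number of zeros of $\psi$ in $(0,\tau^*]$ is locally bounded for $w>0$. Compactness of the side $w=w_0$ gives the second statement.

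If $\tau^*=\infty$, then $w=0$. In this case $B\geq b$ by Lemma~\ref{ltaub}, and $A<B$ for $\tau\geq\bar\tau$ by~\eqref{upos}. Hence $W=2B(2B-A)\geq2b^2$ for $\tau\geq\bar\tau$, and $\psi$ has infinitely many zeros. So $\tau_n^*$ is always finite.

The event at $\tau_n^*$ is a transversal crossing or a simple zero of $\psi$. It persists for nearby parameters, together with the earlier zeros of $\psi$, so $\tau_n^*$ is upper semicontinuous. Now take $0<\tau_0<\tau_n^*$ with $\psi(\tau_0)\ne0$. On $[0,\tau_0]$ the solution avoids the closed conditions (I) and (II), and $\psi$ has fewer than $n$ positive zeros. Both facts persist for nearby parameters. So $\tau_n^*$ is lower semicontinuous as well.
\end{proof}

We enlarge $N$ so that $\psi$ has fewer than $N$ zeros in $(0,\tau^*]$ whenever $w=w_0$. We shall use the Poincar\'e--Miranda theorem~\cite{Kul} in the following form. Let two continuous real functions be given on a rectangle. Suppose the first is negative on one side and positive on the opposite side, and the second has the same property for the other pair of sides. Then they have a common zero.

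\begin{theorem}\label{tper}
For every $n>N$ the system~\eqref{sys} has a periodic solution with $H=0$ such that:
\begin{itemize}
\item[1.] $\delta$ has exactly $2n$ zeros in a minimal period, all of them simple;
\item[2.] $u>0$ at two consecutive zeros of $\delta$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lstop}, the functions
$$F_1(b,w)=s'(\tau_n^*),\qquad F_2(b,w)=y'(\tau_n^*)$$
are continuous on $\mathcal R$. Note that $u'(\tau_n^*)=3F_2-F_1$. We examine the four sides.

{\it Side $b=1/4$.} Properties 1, 3 and 4 of Lemma~\ref{lstart} give $\tau_n^*>\bar\tau$ and $\theta(\bar\tau)<-\sqrt6$. By Proposition~\ref{pvol}, $\theta(\tau_n^*)<0$. Thus $F_1<0$.

{\it Side $b=5/4$.} Here $F_1>0$ by property 5.

{\it Side $w=0$.} Here $F_2>0$ by Lemma~\ref{ltaub}.

{\it Side $w=w_0$.} Here $\tau_n^*=\tau^*$ by the choice of $N$. By Lemma~\ref{lstop}, either $F_1>0$ or $3F_2<F_1$. Hence $F_1>0$ on the compact subset of this side where $F_2\geq0$. For a large constant $C$, the function $F_2-Cw|F_1|$ is therefore negative on the whole side.

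The Poincar\'e--Miranda theorem applies to $F_1$ and $F_2-Cw|F_1|$. It gives a point $(b,w)$ with $F_1=F_2=0$, and necessarily $w>0$. For this point $s'$, $y'$, $x'$ and $u'$ all vanish at $\tau_n^*$. By part 1 of Lemma~\ref{lstop}, neither (I) nor (II) occurs there. So $\tau_n^*=\tau_n<\tau^*$, and
$$x'(\tau_n)=y'(\tau_n)=\delta(\tau_n)=0 .$$
By~\eqref{refl} the solution has period $2\tau_n$, and $\delta=w\psi$ has exactly $2n$ zeros in $[0,2\tau_n)$, all simple.

Since $n-1\geq N$, we have $\bar\tau<\tau_{n-1}<\tau_n<\tau^*$. By~\eqref{upos}, $u>0$ on $[\bar\tau,\tau_n]$, which proves the second assertion. Property 1 of Lemma~\ref{lstart} shows that $u(0)<0$ and that $u$ has exactly one zero in $[0,\bar\tau]$. Thus $u$ changes sign and has exactly two zeros in $[0,2\tau_n)$. The period $2\tau_n$ is therefore minimal.
\end{proof}

For these solutions $v$ is positive and periodic. Hence $t=\frac12\int v\,d\tau$ runs over $\mathbb R$, and the $A_i$ are periodic in $t$. Let $L_n$ be their minimal common period, and let $g_n$ be the corresponding metric~\eqref{metric}. Over $AdS$ we allow any choice of the timelike index for each $n$.

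\begin{corollary}\label{cdist}
For either group $G$, infinitely many of the metrics $g_n$ are pairwise not locally isometric.
\end{corollary}

\begin{proof}
Fix $m$, and suppose that $g_n$ and $g_m$ are isometric on some open sets. Denote the principal curvatures of their slices by $h_i$ and $\tilde h_i$. By Lemma~\ref{lslice}, the unordered triples $\{h_i(t)\}$ and $\{\pm\tilde h_i(\pm t+c)\}$ agree on an interval, for some sign and some $c$. By analyticity they agree on $\mathbb R$ after one fixed permutation of the indices. Every period of $(h_1,h_2,h_3)$ is a period of $(A_1,A_2,A_3)$, because the $\log A_i$ are bounded. Hence $L_n=L_m$.

The function $h_2-h_3=\dot\delta$ is not identically zero, and it has at least $2n$ zeros in a period by Rolle's theorem. Each non-zero difference of the analytic functions $\tilde h_i$ has finitely many zeros in a period. So, for a given $m$, only finitely many $n$ are possible.
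\end{proof}

\section{Closed Einstein manifolds and their geodesics}

Put $\mu_i=1/A_i$. Let $p_0,p_1,p_2,p_3$ be the inner products of the velocity of a geodesic with $\partial_t,e_1,e_2,e_3$. The Hamiltonian of the geodesic flow of~\eqref{metric} is
$$\mathcal H=\frac12\Big(-\varepsilon p_0^2+\sum_i\varepsilon_i\mu_i(t)p_i^2\Big).$$
By~\eqref{comm}, the Hamiltonian system with respect to the affine parameter $\lambda$ is
\begin{equation}\label{geo}
\frac{dt}{d\lambda}=-\varepsilon p_0,\qquad
\frac{dp_0}{d\lambda}=-\frac12\sum_i\varepsilon_i\dot\mu_ip_i^2,\qquad
\frac{dp_i}{d\lambda}=-2\varepsilon_j\varepsilon_k(\mu_j-\mu_k)p_jp_k .
\end{equation}
The component of the geodesic in $G$ is recovered from its velocity $\sum_i\varepsilon_i\mu_ip_ie_i$.

\subsection{The sphere and positive cosmological constant}

\begin{theorem}\label{tS}
For every $\Lambda>0$ there are infinitely many real analytic Lorentzian metrics on $\mathbb R\times S^3$, pairwise not locally isometric, with $\Ric=\Lambda g$ and the following properties.
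\begin{itemize}
\item[1.] The metric is globally hyperbolic, with Cauchy surfaces $\{t\}\times S^3$, and it is periodic in $t$.
\item[2.] No open subset admits a timelike Killing field.
\item[3.] The metric is geodesically complete.
\end{itemize}
Each of them descends to a complete Lorentzian Einstein metric on $S^1\times S^3$.
\end{theorem}

\begin{proof}
Take $G=S^3$ and the metrics $(2/\Lambda)g_n$. They are Einstein by Lemma~\ref{lE}, and infinitely many are distinct by Corollary~\ref{cdist}. It remains to check the three properties for $g_n$.

The $A_i$ lie between two positive constants. A causal curve parametrized by $t$ therefore has bounded speed in the round sphere. If it is inextendible, it meets every slice exactly once. This proves property 1. The slices are spacelike, so property 2 follows from Lemma~\ref{lslice}.

By~\eqref{geo}, the sum $p_1^2+p_2^2+p_3^2$ is a first integral. Since $\mathcal H$ is another one, $p_0$ is bounded too. Thus the velocity of any geodesic of $(\mathbb R/L_n\mathbb Z)\times S^3$ stays in a compact subset of the tangent bundle. This quotient is complete, and so is its covering $\mathbb R\times S^3$.
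\end{proof}

\subsection{Anti-de Sitter group and negative cosmological constant}\label{sAdS}

Over $AdS$ the corresponding first integral $\sum\varepsilon_ip_i^2$ is indefinite and gives no bound. To find an incomplete geodesic we set
$$c_i=\mu_j-\mu_k,\qquad D=\sum_ic_i\dot\mu_i .$$
Observe that $\sum c_i=\sum c_i\mu_i=0$.

\begin{lemma}\label{lD}
For each solution of Theorem~\ref{tper} there is a value $t_0$ at which $D=0$ and $\mu_1,\mu_2,\mu_3$ are distinct.
\end{lemma}

\begin{proof}
At a point where $\mu_j=\mu_k$ we have
\begin{equation}\label{Dwall}
D=(\mu_j-\mu_i)(\dot\mu_j-\dot\mu_k).
\end{equation}
At a zero of $\delta$ this gives $D=2(A^{-1}-B^{-1})B^{-1}\dot\delta$. Take two consecutive zeros of $\delta$ at which $u>0$, that is, $A<B$. Then $D$ has opposite signs at them, so it vanishes at some $t_0$ strictly between. There $\mu_2\ne\mu_3$.

Suppose that $\mu_1(t_0)=\mu_l(t_0)$ for $l=2$ or $l=3$. Then~\eqref{Dwall} gives $\dot\mu_1(t_0)=\dot\mu_l(t_0)$. By uniqueness and the symmetry of~\eqref{sys}, $A_1\equiv A_l$. This is impossible, since $A_1<A_2=A_3$ at the two chosen zeros.
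\end{proof}

\begin{theorem}\label{tA}
Let $\Lambda<0$, and let $\Gamma$ be a cocompact lattice in $AdS=\SU(1,1)$. Then the closed 4-manifold $S^1\times(\Gamma\backslash AdS)$ carries infinitely many real analytic Lorentzian metrics with $\Ric=\Lambda g$, pairwise not locally isometric, each of which has an incomplete lightlike geodesic.
\end{theorem}

\begin{proof}
Take a solution from Theorem~\ref{tper} and the value $t_0$ from Lemma~\ref{lD}. Assign the field $T$ to the index whose $\mu_i(t_0)$ lies between the other two. The metric $g_n$ is periodic in $t$ and invariant under left translations, so it descends to $(\mathbb R/L_n\mathbb Z)\times(\Gamma\backslash AdS)$. By Lemma~\ref{lE} and Corollary~\ref{cdist}, the metrics $(2/|\Lambda|)g_n$ satisfy $\Ric=\Lambda g$ and infinitely many of them are distinct.

At $t_0$ the numbers $c_i$ are non-zero. Those of the two spacelike indices have the same sign, and that of the timelike index has the opposite sign. So we may write
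$$c_i(t_0)=\kappa\,\varepsilon_iq_i^2,\qquad q_i>0,\quad\kappa=\pm1 .$$
We look for a solution of~\eqref{geo} in the form
$$t\equiv t_0,\qquad p_0\equiv0,\qquad p_i=q_if(\lambda).$$
The first equation holds. So does the second, because $\sum\varepsilon_i\dot\mu_ip_i^2=\kappa f^2D(t_0)=0$. Since $\varepsilon_j\varepsilon_k=-\varepsilon_i$, each of the remaining three reduces to
$$\frac{df}{d\lambda}=2\kappa\,q_1q_2q_3\,f^2 .$$
We take $f=(1-2\kappa q_1q_2q_3\lambda)^{-1}$. The resulting geodesic is lightlike, because $2\mathcal H=\kappa f^2\sum c_i\mu_i=0$. The $p_i$ are continuous functions on the tangent bundle of the quotient, and they become infinite at a finite value of $\lambda$. Hence the geodesic is incomplete.
\end{proof}

\begin{corollary}
Closed Lorentzian Einstein manifolds with $\Lambda<0$ exist in every dimension $d\geq3$. For $d=4$ and for all $d\geq6$ there are incomplete ones with $\Lambda<0$ and complete ones with $\Lambda>0$.
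\end{corollary}

\begin{proof}
The case $d=4$ is given by Theorems~\ref{tS} and~\ref{tA}. For $d\geq6$, multiply these examples by a round sphere or by a closed hyperbolic manifold of dimension $d-4$, scaled to have the same $\Lambda$. For $d=3$ and $d=5$, use $\Gamma\backslash AdS$ and its product with a closed hyperbolic surface.
\end{proof}

\begin{remark}
The universes of Theorem~\ref{tS} neither recollapse nor expand without bound. We do not claim that they are stable, so they do not contradict versions of the cosmic no-hair conjecture that concern generic initial data. The construction also leaves undecided whether a closed Lorentzian Einstein 5-manifold with $\Lambda>0$ exists.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} S.~Alexakis, V.~Schlue, Non-existence of time-periodic vacuum space-times, J. Differential Geom. 108 (2018) 1--62.

\bibitem{Avez} A.~Avez, Essais de g\'eom\'etrie riemannienne hyperbolique globale. Applications \`a la relativit\'e g\'en\'erale, Ann. Inst. Fourier 13 (1963) 105--190.

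\bibitem{BKL} V.~A.~Belinskii, I.~M.~Khalatnikov, E.~M.~Lifshitz, Oscillatory approach to a singular point in the relativistic cosmology, Adv. Phys. 19 (1970) 525--573.

\bibitem{Bohm} C.~B\"ohm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, Invent. Math. 134 (1998) 145--176.

\bibitem{CM} E.~Calabi, L.~Markus, Relativistic space forms, Ann. of Math. 75 (1962) 63--76.

\bibitem{Car} Y.~Carri\`ere, Autour de la conjecture de L.~Markus sur les vari\'et\'es affines, Invent. Math. 95 (1989) 615--628.

\bibitem{CMV} D.-C.~Chang, I.~Markina, A.~Vasil'ev, Sub-Lorentzian geometry on anti-de Sitter space, J. Math. Pures Appl. 90 (2008) 82--110.

\bibitem{Chern} S.-S.~Chern, Pseudo-Riemannian geometry and the Gauss--Bonnet formula, An. Acad. Brasil. Ci\^enc. 35 (1963) 17--26.

\bibitem{Gal} G.~J.~Galloway, Splitting theorems for spatially closed space-times, Comm. Math. Phys. 96 (1984) 423--429.

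\bibitem{GLP} G.~W.~Gibbons, H.~L\"u, C.~N.~Pope, Einstein metrics on group manifolds and cosets, J. Geom. Phys. 61 (2011) 947--960.

\bibitem{GL} M.~Guediri, J.~Lafontaine, Sur la compl\'etude des vari\'et\'es pseudo-riemanniennes, J. Geom. Phys. 15 (1995) 150--158.

\bibitem{HS} G.~T.~Horowitz, J.~E.~Santos, Geons and the instability of anti-de Sitter spacetime, Surv. Differ. Geom. 20 (2015) 321--335.

\bibitem{King} D.~H.~King, Gravity-wave insights to Bianchi type-IX universes, Phys. Rev. D 44 (1991) 2356.

\bibitem{Kl} B.~Klingler, Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante, Math. Ann. 306 (1996) 353--370.

\bibitem{Kul} W.~Kulpa, The Poincar\'e--Miranda theorem, Amer. Math. Monthly 104 (1997) 545--550.

\bibitem{Mil} J.~Milnor, Curvatures of left invariant metrics on Lie groups, Adv. Math. 21 (1976) 293--329.

\bibitem{Mis} C.~W.~Misner, Mixmaster universe, Phys. Rev. Lett. 22 (1969) 1071--1074.

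\bibitem{OOST} H.~P.~de Oliveira, A.~M.~Ozorio de Almeida, I.~Dami\~ao Soares, E.~V.~Tonini, Homoclinic chaos in the dynamics of a general Bianchi type-IX model, Phys. Rev. D 65 (2002) 083511.

\bibitem{Rin} H.~Ringstr\"om, The Bianchi IX attractor, Ann. Henri Poincar\'e 2 (2001) 405--500.

\bibitem{Tipler} F.~J.~Tipler, General relativity, thermodynamics, and the Poincar\'e cycle, Nature 280 (1979) 203--205.

\bibitem{Wald} R.~M.~Wald, Asymptotic behavior of homogeneous cosmological models in the presence of a positive cosmological constant, Phys. Rev. D 28 (1983) 2118--2120.

\end{thebibliography}

\end{document}
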